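\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Exact asymptotics of the Fox--Li determinant]{Exact asymptotics of the Fox--Li determinant. Laser modes and the Heisenberg domain wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the outer eigenvalues of the Fox--Li operator of laser theory at large Fresnel number. This decides the validity of the formula proposed by Vainshtein in 1963. Its powers are correct, but its constant is correct only on average: the diffraction loss contains an explicit almost periodic term of the same order. For circular mirrors the Fox--Li determinant is a limit of the domain wall six-vertex partition function on the critical line $\Delta=-1$. From this we prove St\'ephan's law $t^{1/2}e^{-\zeta(3/2)\sqrt{t/\pi}}$ for the return probability of a domain wall in the Heisenberg chain, up to an explicit factor $t^{o(1)}$. This factor has a limiting distribution but, contrary to the prediction, is unbounded. The proofs use a Riemann--Hilbert problem with a non-analytic weight, whose lenses are opened until they meet along a ray.
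\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

Consider light travelling back and forth between two plane parallel strip mirrors. In the model of Fox and Li \cite{FL}, one transit acts on the field as the operator
\[
(\mathcal Ff)(x)=\sqrt{\frac{\omega}{\pi i}}\int_{-1}^1e^{i\omega(x-y)^2}f(y)\,dy,\qquad f\in L^2(-1,1),
\]
where $\omega/\pi$ is the Fresnel number. The eigenfunctions are the modes of the resonator, and a mode with eigenvalue $\lambda$ loses the fraction $1-|\lambda|^2$ of its energy per transit. For $-\frac12\le\nu\le\frac12$, let $T_\nu$ be the operator on $L^2(0,1)$ with kernel
\begin{equation}\label{T}
T_\nu(x,y)=2\omega\, e^{-i\pi(\nu+1)/2}\sqrt{xy}\;e^{i\omega(x^2+y^2)}J_\nu(2\omega xy).
\end{equation}
Then $T_{-1/2}$ and $T_{1/2}$ are the even and odd parts of $\mathcal F$, while $T_0$ describes the rotationally symmetric modes of circular mirrors. Our large parameter is
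\[
R=2\sqrt\omega .
\]

Let $j_{\nu,n}$ be the $n$th positive zero of $J_\nu$. By treating the resonator as an open waveguide, Vainshtein \cite{Va} arrived at the formula
\begin{equation}\label{vain}
\lambda_{\nu,n}\approx\exp\bigg(-\frac{i\,j_{\nu,n}^2}{(R+e^{i\pi/4}\ell_0)^2}\bigg),\qquad \ell_0=-\frac{\zeta(1/2)}{\sqrt\pi}=0.8239\ldots
\end{equation}
For the $n$th eigenvalue of $\mathcal F$ it predicts
\begin{equation}\label{vainloss}
-\ln|\lambda_n|\sim\frac{\pi^2n^2}{16\,\omega^{3/2}}\cdot\frac{\ell_0}{\sqrt2},\qquad\omega\to\infty .
\end{equation}
Our first problem is to decide whether this is true.

The second problem concerns the spin-$\frac12$ chain
\[
H_\Delta=\sum_{j\in\mathbb Z}\Big(S^1_jS^1_{j+1}+S^2_jS^2_{j+1}+\Delta\big(S^3_jS^3_{j+1}-\tfrac14\big)\Big)
\]
at the Heisenberg point $\Delta=1$. Let $\Psi$ have its spins up for $j\le0$ and down for $j\ge1$. Let $\mathcal A(t)=\langle\Psi,e^{-itH_1}\Psi\rangle$, understood as a limit over finite open chains. St\'ephan \cite{St} predicted that
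\begin{equation}\label{steph}
|\mathcal A(t)|^2=e^{-\zeta(3/2)\sqrt{t/\pi}}\;t^{1/2}\,O(1).
\end{equation}
The two problems are connected through the six-vertex model with domain wall boundary conditions on the line $\Delta=-1$, studied by Bleher and Bothner \cite{BB}. Both $\mathcal A(t)$ and $\det(1-T_0)$ are limits of its partition function.

To state the results, put $k_n=\sqrt{2\pi n}$ for $n\ge1$, and define
\begin{equation}\label{cuK}
c(z)=\exp\bigg(\frac z\pi\int_0^\infty\frac{\ln(1-e^{-p^2})}{p^2+z^2}\,dp\bigg),\quad
u_n=\frac{c(e^{-i\pi/4}k_n)}{\sqrt{2k_n^3}},\quad K_{ln}=\frac{k_lk_n}{k_l+k_n}\,u_lu_n .
\end{equation}
We will see that $u\in\ell^2$ and $\|K\|\le\frac12$. For $|E|<1$ and $|\Im E|<1/(2R)$, let $Y$ be the diagonal matrix with entries
\begin{equation}\label{Y}
Y_n=\exp\big(2iR\sqrt{2\pi n+E}-i\pi\nu\big).
\end{equation}
Let $Y^{(N)}$ be obtained by replacing the entries with $n>N$ by zero, and set
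\begin{equation}\label{ThLa}
\Theta_\nu(R,E)=u^TY(1+KY)^{-1}u,\qquad\Lambda_\nu(R,E)=\lim_{N\to\infty}\tr\ln\big(1+KY^{(N)}\big).
\end{equation}
The limit exists by Proposition \ref{plimit}. We omit the argument $E$ when it is zero. Finally, let
\begin{equation}\label{C0}
\delta_\nu=e^{i\pi/4}\ell_0+i\Theta_\nu,\qquad
C_0=\exp\bigg(\frac1{4\pi}\sum_{n=1}^\infty\frac{s_n-\pi}{n}\bigg),\qquad s_n=\sum_{l=1}^{n-1}\frac1{\sqrt{l(n-l)}} .
\end{equation}

\begin{theorem}\label{t1}
Fix $\nu\in[-\frac12,\frac12]$. Put $\Phi=\sqrt R\,k^{-\nu}J_\nu(kR)$, $\Phi'=\partial\Phi/\partial R$ and $\theta=|k|+R^{-1}$. There is $\varepsilon>0$ such that, as $R\to\infty$,
\begin{equation}\label{main}
\begin{aligned}
\det\big(1-e^{ik^2}T_\nu\big)={}&\sqrt{2\pi}\,C_0\,e^{-i\pi(2\nu+1)/8}\,e^{\rho\, b(\mu)+\Lambda_\nu(R,k^2)}\\
&\times\Big[\Phi+\delta_\nu(R,k^2)\,\Phi'+O\big(\theta(|\Phi|+|\Phi'|)\big)\Big]
\end{aligned}
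\end{equation}
uniformly in
\[
\Omega=\big\{k\in\mathbb C:\ |k|\le\varepsilon,\ \min(|\Re k|,|\Im k|)\le R^{-1}\big\}.
\]
Here $\rho=e^{-i\pi/4}R$ and $\mu=e^{-i\pi/4}k$. The function $b$ is even and analytic, it is given by \eqref{W}, and $b(0)=-\zeta(3/2)/(2\sqrt\pi)$.
\end{theorem}

The zeros of \eqref{main} give the modes.

\begin{theorem}\label{t2}
Fix $\nu\in[-\frac12,\frac12]$. There are $\varepsilon_1,\varepsilon_2>0$ such that the following holds for large $R$. For every $n$ with $j_{\nu,n}\le\varepsilon_1R$, the operator $T_\nu$ has a simple eigenvalue
\begin{equation}\label{eig}
\lambda_{\nu,n}=\exp\bigg(-\frac{i\,j_{\nu,n}^2}{\big(R+\delta_\nu(R,j_{\nu,n}^2/R^2)+O(n/R)\big)^2}\bigg),
\end{equation}
with an error term uniform in $n$. These eigenvalues are distinct, and they include every eigenvalue with $|\lambda|\ge1-\varepsilon_2R^{-2}$.
\end{theorem}

In particular, for fixed $n$ and $\nu=(-1)^n/2$, the $n$th eigenvalue of $\mathcal F$ satisfies
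\begin{equation}\label{loss}
-\ln|\lambda_n|=\frac{\pi^2n^2}{16\,\omega^{3/2}}\bigg(\frac{\ell_0}{\sqrt2}+\Re\Theta_\nu(2\sqrt\omega)\bigg)+O(\omega^{-2}).
\end{equation}
The value of \eqref{main} at $k=0$ gives the return probability.

\begin{theorem}\label{t3}
As $t\to\infty$,
\[
|\mathcal A(t)|^2=2\pi C_0^2\,\sqrt{2t}\;e^{-\zeta(3/2)\sqrt{t/\pi}}\;e^{2\Re\Lambda_0(\sqrt{2t})}\Big(1+O\big(t^{-1/2}\big)\Big).
\]
\end{theorem}

To compare these formulas with the predictions, we need to know how $\Theta_\nu$ and $\Lambda_\nu$ behave.

\begin{theorem}\label{t4}
For every $\nu\in[-\frac12,\frac12]$:
\begin{enumerate}
\item $\Theta_\nu(R)$ is an absolutely convergent trigonometric series in $R$ with positive frequencies, and $|\Theta_\nu(R)|<\frac16$. Its mean value is zero. Neither its real nor its imaginary part has a limit as $R\to\infty$.
\item $\Lambda_\nu(R)=o(\ln R)$ as $R\to\infty$.
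\item If $R$ is uniformly distributed on $[0,X]$ and $X\to\infty$, then $\Lambda_\nu(R)$ converges in law. The limit has mean zero and finite variance.
\item $\limsup_{R\to\infty}\Re\Lambda_\nu(R)=+\infty$ and $\liminf_{R\to\infty}\Re\Lambda_\nu(R)=-\infty$.
\end{enumerate}
\end{theorem}

{\it Remark.} Since $\ell_0/\sqrt2=0.58\ldots$, the loss has exactly the order predicted in \eqref{vainloss}. However, $\omega^{3/2}\ln|\lambda_n|$ has no limit, so \eqref{vainloss} is false as an asymptotic formula. It becomes true after averaging over $\sqrt\omega$. In \eqref{steph} the exponential and the power of $t$ are correct. The remaining factor is bounded in probability, but it is bounded neither above nor away from zero. We do not describe the inner part of the spectrum, nor the circular modes with nonzero angular momentum.

\smallskip

The existence of eigenvalues of $\mathcal F$ was shown by Newman and Morgan \cite{NM}. Landau \cite{La} proved that every point of the unit circle is an approximate eigenvalue for large $\omega$, so the true eigenvalues cannot be located from approximate eigenfunctions alone; see also \cite{TE}. B\"ottcher, Brunner, Iserles and N\o rsett \cite{BBIN} found the distribution of the singular values and discussed \eqref{vain} heuristically. The survey \cite{BGI} presents the eigenvalue problem as open, and we know of no earlier proof even of the order of the loss. Coupling between waveguide modes at the edge of a mirror, which is what $K$ describes, is a familiar idea in optics \cite{CF}. For the spin chain, St\'ephan \cite{St} found the determinant formula for $\mathcal A(t)$, and the sums $s_n$ occur in his imaginary time computation. His real time law \eqref{steph} was not proved there.

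One step of our method resembles a step in \cite{BB}. Bleher and Bothner have a weight which is not analytic at the origin. They continue it separately from the two half-lines, and they let the left and right lenses meet along a transversal segment. The jump left on that segment vanishes at the origin, and they estimate it directly. Our weight is $|p|^{2\nu+1}(1-e^{-p^2-\mu^2})$, and we let the lenses fill a half-plane and meet along a ray. The jump on the ray is again negligible, and for $\nu=\pm\frac12$ it is absent. The new feature is that the lenses sweep over infinitely many zeros of the weight. Half of these contribute terms that do not decay, and they produce $\Theta_\nu$ and $\Lambda_\nu$.

The resulting identity, Proposition \ref{pexact}, is of the type found by Geronimo and Case \cite{GC} and by Borodin and Okounkov \cite{BO}. See \cite{BC} for Wiener--Hopf operators, \cite{Go} for a formula for Bessel operators, and Dyson \cite{Dy} for the passage between Gelfand--Levitan and Marchenko determinants. Standard facts about Bessel functions are taken from \cite[Chapter 10]{DLMF}.

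The paper is arranged as follows. Section 2 introduces the Szeg\H o function. Sections 3--6 set up and transform a Riemann--Hilbert problem (RHP) for real parameters. Section 7 turns the outcome into an exact formula and continues it to complex parameters, and Section 8 isolates its oscillating part. The four theorems are proved in Sections 9--12.

\section{Rescaling and the Szeg\H o function}

Put $a=(4\nu^2-1)/8$ and $V(y)=2a/y^2$. The Hankel transform, with kernel $\sqrt{py}\,J_\nu(py)$, is unitary on $L^2(0,\infty)$. Let $L$ be the realization of $-d^2/dy^2+V$ which it turns into multiplication by $p^2$. The kernel of $e^{-L}$ is
\[
G(x,y)=\tfrac12\sqrt{xy}\;e^{-(x^2+y^2)/4}I_\nu(xy/2).
\]
Define
\[
D(\mu,\rho)=\det\big(1-e^{-\mu^2}G\big)_{L^2(0,\rho)} .
\]
After rescaling to $(0,1)$ the kernel is $\rho\,G(\rho x,\rho y)$. By the power series of $I_\nu$, this is an analytic family of trace class operators for $\Re\rho>0$. At $\rho=e^{-i\pi/4}R$ it equals \eqref{T}. Thus $T_\nu$ is unitarily equivalent to the compression of $e^{-iL}$ to $L^2(0,R)$, and
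\begin{equation}\label{DT}
\det\big(1-e^{ik^2}T_\nu\big)=D\big(e^{-i\pi/4}k,\,e^{-i\pi/4}R\big).
\end{equation}

From now on $|\mu|<\mu_0$, where $\mu_0<\frac12$ is a small constant. Write $\hat f(y)=\frac1\pi\int_0^\infty f(p)\cos(py)\,dp$, and let
\[
w(z)=1-e^{z^2-\mu^2},\qquad \psi(p)=\ln\frac{(1+p^2)\,w(ip)}{p^2+\mu^2},\qquad\kappa_n=\sqrt{\mu^2+2\pi in}\quad(n\ne0),
\]
with principal square roots. The function $\psi$ is even, analytic in $\mu^2$ and in the strip $|\Im p|\le\frac12$, and it is $O((1+|p|)^{-2})$ there. Hence $\hat\psi(y)=O(e^{-y/2})$. For $\Re z>-\frac12$ define
\begin{equation}\label{W}
W(z)=\frac{e^{\ell z}}{1+z}\exp\int_0^\infty e^{-zy}\hat\psi(y)\,dy,\qquad\ell=1+\int_0^\infty y\hat\psi(y)\,dy,\qquad b=\hat\psi(0)-1 .
\end{equation}
All three are analytic in $\mu^2$.

\begin{proposition}\label{pW}
\begin{enumerate}
\item $W$ is entire, has no zeros in $\Re z\ge0$, and satisfies
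\[
W(z)W(-z)=\frac{w(z)}{\mu^2-z^2}.
\]
The function $S(z)=W(z)/W(-z)$ is $1+O(z^3)$ at the origin, uniformly in $\mu$. Its poles are the points $\kappa_n$, $n\ne0$.
\item For fixed $\mu>0$, we have $W(z)=z^{-1}e^{\ell z}\big(1+b/z+O(z^{-2})\big)$ as $z\to\infty$ in $\Re z\ge0$.
\item For $|z|\ge1$ and $|\arg z|\le3\pi/8$,
\[
W(z)=z^{-1}e^{\ell z}c(z)\big(1+O(\mu^2/z)\big),\quad|c(z)|\le1,\quad\ln c(z)=O(z^{-1}),\quad c'(z)=O(z^{-2}).
\]
\item At $\mu=0$ we have $\ell=\ell_0$ and $b=-\zeta(3/2)/(2\sqrt\pi)$.
\end{enumerate}
\end{proposition}

\begin{proof}
On the imaginary axis the product formula is Fourier inversion, and it continues $W$ to the left half-plane. The choice of $\ell$ gives $W'(0)=0$, so the odd function $\ln S$ is $O(z^3)$. This proves (1).

For $\mu>0$, the function $\varphi(p)=\ln(1-e^{-p^2-\mu^2})$ is a Schwartz function, and
\begin{equation}\label{phihat}
\hat\varphi(y)=\hat\psi(y)+\frac{e^{-y}-e^{-\mu y}}y=-\sum_{n=1}^\infty\frac{e^{-n\mu^2-y^2/(4n)}}{2\sqrt\pi\,n^{3/2}} .
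\end{equation}
By Frullani's integral, $W(z)=(z+\mu)^{-1}e^{\ell z}\exp\int_0^\infty e^{-zy}\hat\varphi(y)\,dy$. Also $b=\hat\varphi(0)-\mu$. Integration by parts gives (2), and letting $\mu\to0$ gives $b(0)$.

For $\Re z>0$ the integral in the formula for $W$ in \eqref{W} equals $\frac z\pi\int_0^\infty\psi(p)(p^2+z^2)^{-1}dp$. At $\mu=0$ this gives $W=z^{-1}e^{\ell z}c(z)$. Now (3) follows from $\partial\psi/\partial(\mu^2)=O((1+p^2)^{-1})$, from $\Re\frac z{p^2+z^2}>0$, and from $|p^2+z^2|\ge|z|^2/\sqrt2$ in the sector. Finally, at $\mu=0$ the condition $W'(0)=0$ reads
\[
\ell=-\frac1\pi\int_0^\infty\ln\frac{1-e^{-p^2}}{p^2}\,\frac{dp}{p^2}=-\frac1\pi\int_0^\infty\Big(\frac1{e^s-1}-\frac1s\Big)\frac{ds}{\sqrt s}=-\frac{\zeta(1/2)}{\sqrt\pi}.\qedhere
\]
\end{proof}

\section{Riemann--Hilbert problem for the resolvent}

In Sections 3--6 the parameters $\mu$ and $\rho$ are real and positive. Introduce
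\[
g_z(y)=\sqrt{2\pi zy}\;I_\nu(zy),\qquad h_z(y)=\sqrt{2zy/\pi}\;K_\nu(zy).
\]
Primes on these functions denote derivatives in $y$. Both solve $f''=(z^2+V)f$, and $h_zg_z'-h_z'g_z=2z$. For $|\arg(zy)|\le9\pi/8$ and $|zy|\to\infty$,
\begin{equation}\label{hasy}
h_z(y)\ \text{ and }\ -z^{-1}h_z'(y)\quad\text{both equal}\quad e^{-zy}\Big(1+\frac a{zy}+O\big((zy)^{-2}\big)\Big).
\end{equation}
Since $|\nu|\le\frac12$, throughout the same sector we have
\begin{equation}\label{hbd}
|h_z(y)|\le C|e^{-zy}|,\qquad|h_z'(y)|\le C\big(|z|+|y|^{-1}\big)|e^{-zy}| .
\end{equation}

Choose $\eta=e^{-i\pi/8}$ or $\eta=e^{i\pi/8}$. The ray $\Gamma=\eta\,(0,\infty)$, oriented outwards, divides the half-plane $\Re z\ge0$ into two parts. Put
\[
z^*=e^{\mp i\pi}z,\qquad\sigma_z=e^{\pm i\pi(\nu+1/2)},
\]
with the upper signs above $\Gamma$ and the lower signs below it. The continuation formula for $K_\nu$ becomes
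\begin{equation}\label{conn}
g_z=h_{z^*}+\sigma_zh_z .
\end{equation}

As $\|e^{-\mu^2}G\|<1$, there is a unique function $r$ with
\begin{equation}\label{r}
r(y)=e^{-\mu^2}\Big(G(y,\rho)+\int_0^\rho G(y,s)r(s)\,ds\Big),\qquad y>0 .
\end{equation}
It is the resolvent kernel with one argument at the endpoint, so
\begin{equation}\label{dD}
\partial_\rho\ln D=-r(\rho).
\end{equation}
By \eqref{r}, $y^{-\nu-1/2}r(y)$ is even and entire, and $r$ and its derivatives are $O(e^{-y^2/8})$ as $y\to+\infty$. Define
\[
P(z)=g_z(\rho)+\int_0^\rho r(y)g_z(y)\,dy,\qquad Q(z)=h_z(\rho)-\int_\rho^\infty r(y)h_z(y)\,dy .
\]
These functions take the place of an orthogonal polynomial and its Cauchy transform. They have the following properties.

\begin{itemize}
\item $P$ and $Q$ are analytic on the Riemann surface of $\ln z$, and bounded as $z\to0$ in $\Re z\ge0$.
\item They satisfy the relation
\begin{equation}\label{jump}
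w(z)P(z)=Q(z^*)+\sigma_zQ(z).
\end{equation}
On the imaginary axis this is a jump condition in the variable $z^2$.
\item As $z\to\infty$ in $\Re z\ge0$,
\begin{equation}\label{PQ}
P=g_z(\rho)+\frac{r(\rho)g_z'(\rho)+O(e^{z\rho})}{z^2},\qquad Q=h_z(\rho)+\frac{r(\rho)h_z'(\rho)+O(e^{-z\rho})}{z^2}.
\end{equation}
\end{itemize}

To see \eqref{jump}, use Weber's integral $\int_0^\infty G(x,y)g_z(y)\,dy=e^{z^2}g_z(x)$. Together with \eqref{r} it gives $\int_0^\infty rg_z=e^{z^2-\mu^2}P$. Hence $wP=g_z(\rho)-\int_\rho^\infty rg_z$, and we apply \eqref{conn}. To see \eqref{PQ}, write $g_z=z^{-2}(g_z''-Vg_z)$, do the same for $h_z$, and integrate by parts twice. The boundary term $rg_z'-r'g_z$ vanishes at $y=0$, and $r''-Vr$ is integrable.

\section{First transformation of the RHP -- Division by the Szeg\H o function}

Set $x=\rho+\ell$ and
\[
p(z)=(\mu^2-z^2)W(z)P(z),\qquad q(z)=Q(z)/W(z).
\]
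Then $p(\mu)=0$, and \eqref{jump} turns into
\begin{equation}\label{jump2}
p(z)=q(z^*)+\sigma_zS(z)q(z).
\end{equation}
Equivalently, $q(z^*)=(\mu^2-z^2)W(z)\big(P-\sigma_zQ/w\big)$.

Let $z\to\infty$ along the semicircles $|z|^2=(2N+1)\pi$, $\Re z\ge0$. There $|1/w-1|\le C\min(1,|e^{z^2}|)$, so $(1/w-1)e^{-2z\rho}$ is exponentially small. Therefore \eqref{conn} and \eqref{PQ} give
\[
P-\sigma_zQ/w=h_{z^*}(\rho)+z^{-2}\big(r(\rho)h_{z^*}'(\rho)+O(e^{z\rho})\big).
\]
With \eqref{hasy} and Proposition \ref{pW}(2) we obtain
\begin{equation}\label{qasy}
q(z)=e^{-zx}\big(z+\gamma+O(z^{-1})\big),\qquad q(z^*)=e^{zx}\big(-z+\gamma+O(z^{-1})\big),
\end{equation}
where $\gamma=a/\rho-r(\rho)-b$.

\section{Second transformation of the RHP -- Lenses that meet along a ray}

We open one lens from each half of the imaginary axis and extend both up to $\Gamma$. That is, we put
\begin{equation}\label{lens}
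\tilde p(z)=p(z)-\sigma_z\big(S(z)-1\big)q(z)=q(z^*)+\sigma_zq(z).
\end{equation}
The pair $(\tilde p,q)$ now obeys the same relation \eqref{conn} as $(g_z,h_z)$. In exchange, $\tilde p$ has simple poles at the points $\kappa_n$. It also has the jump
\[
\tilde p_+-\tilde p_-=-2i\cos(\pi\nu)\,(S-1)\,q\qquad\text{on }\Gamma,
\]
which vanishes to third order at the origin.

We record these data in a complex measure $m$. On $\Gamma$ it is
\[
dm(\kappa)=-\frac{\cos\pi\nu}\pi\,\frac{S(\kappa)-1}{\kappa^2-\mu^2}\,d\kappa .
\]
In addition it has atoms at $\kappa_0:=\mu$ and at the points $\kappa_n$, whose masses are the residues of $\sigma_z(S(z)-1)/(z^2-\mu^2)$. Since $S/(z^2-\mu^2)=-W^2/w$, these masses are
\begin{equation}\label{atoms}
m_0=\sigma_\mu\frac{S(\mu)-1}{2\mu},\qquad m_n=\sigma_{\kappa_n}\frac{W(\kappa_n)^2}{2\kappa_n}\quad(n\ne0).
\end{equation}

\section{Third transformation of the RHP -- Removal of the Bessel model}

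Functions $g$ and $h$ written without an argument are evaluated at $y=x$. Define $\alpha(z)$ and $\beta(z)$ by
\begin{equation}\label{ab}
\tilde p=\alpha g_z+\beta g_z',\qquad q=\alpha h_z+\beta h_z' .
\end{equation}
Explicitly, $\alpha=(qg_z'-\tilde ph_z')/(2z)$ and $\beta=(\tilde ph_z-qg_z)/(2z)$. Both are $O(z^{-1})$ at the origin.

By \eqref{conn} and \eqref{lens}, the system \eqref{ab} says that $q=\alpha h+\beta h'$ holds at $z$ and at $z^*$ with the same coefficients. For $s>0$, the pairs $\{z,z^*\}$ belonging to $z=is$ and $z=-is$ coincide. Hence $\alpha$ and $\beta$, as functions of $z^2$, are analytic across the negative axis. By \eqref{hasy} and \eqref{qasy}, on the large semicircles
\begin{equation}\label{ainf}
\beta\to-1,\qquad\alpha\to\alpha_\infty=\frac a\rho-\frac ax-r(\rho)-b .
\end{equation}
Cauchy's formula in the variable $z^2$ now gives
\begin{equation}\label{cauchy}
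\alpha(z)=\alpha_\infty-\int_{\kappa\ne\mu}\frac{\kappa^2-\mu^2}{\kappa^2-z^2}\,h_\kappa'\,q(\kappa)\,dm,\qquad
\beta(z)=-1+\int_{\kappa\ne\mu}\frac{\kappa^2-\mu^2}{\kappa^2-z^2}\,h_\kappa\,q(\kappa)\,dm .
\end{equation}

Put $v=g_\mu'/g_\mu$ and $f_\kappa=vh_\kappa-h_\kappa'$, so that $f_\mu=2\mu/g_\mu$. The condition $p(\mu)=0$ means that $\tilde p(\mu)=-2\mu\,m_0\,q(\mu)$. We insert this and \eqref{cauchy} into the first equation of \eqref{ab} at $z=\mu$, and find
\begin{equation}\label{ainf2}
\alpha_\infty=v-\int f_\kappa\,q(\kappa)\,dm ,
\end{equation}
where the atom at $\mu$ is now included. Next we insert \eqref{cauchy} and \eqref{ainf2} into the second equation of \eqref{ab}. We use the identities
\begin{align*}
\frac{h_\kappa h_z'-h_\kappa'h_z}{\kappa^2-z^2}&=\int_x^\infty h_z(y)h_\kappa(y)\,dy,\\
-h_zh_\kappa'&=\int_x^\infty\Big(h_z'(y)h_\kappa'(y)+\big(\kappa^2+V(y)\big)h_z(y)h_\kappa(y)\Big)dy .
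\end{align*}
The result is the integral equation
\begin{equation}\label{inteq}
q(z)+\int B_v(z,\kappa)\,q(\kappa)\,dm(\kappa)=f_z,\qquad\Re z>0,
\end{equation}
with the symmetric kernel
\begin{equation}\label{B}
B_v(z,\kappa)=v\,h_zh_\kappa+\int_x^\infty\Big(h_z'(y)h_\kappa'(y)+\big(V(y)+\mu^2\big)h_z(y)h_\kappa(y)\Big)dy .
\end{equation}

\section{An exact formula for the determinant}

We now allow complex parameters. For $\eta=e^{\mp i\pi/8}$ and a large constant $R_0$, consider the domain
\begin{equation}\label{dom}
0<|\mu|<\mu_0,\quad-\frac\pi{16}<\pm\arg\mu<\frac{9\pi}{16},\qquad|\rho|>R_0,\quad|\arg\rho|<\frac\pi4 .
\end{equation}
The two choices of $\eta$ together cover all small $\mu\neq0$ with $\Re\mu\ge0$. We define $x$ and $m$ as before. In \eqref{B} we regard $v$ as a free parameter, and we integrate along $y=x+\eta s$, $s>0$. On the support of $m$ we have $|\arg(\kappa\eta)|\le7\pi/16$, so the integral converges. For real parameters its value is unchanged.

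Put $\theta=|\mu|+|\rho|^{-1}$ and $\mathcal H=L^2(0,\infty)\oplus L^2(0,\infty)\oplus\mathbb C$. Define vectors in $\mathcal H$ and a multiplication operator by
\[
\xi_\kappa=\big(h_\kappa'(y),\ \theta h_\kappa(y),\ h_\kappa(x)\big),\qquad M_v=\diag\big(\eta,\ \eta\,\theta^{-2}(V(y)+\mu^2),\ v\big).
\]
Then $B_v(z,\kappa)=\xi_z^TM_v\xi_\kappa$, where $T$ denotes the transpose without conjugation. The operator $M_v$ is uniformly bounded for $|v|\le1$. By \eqref{hbd},
\[
\|\xi_\kappa\|^2\le C\big(1+|\kappa|+\theta^2/|\kappa|\big)\,|e^{-2\kappa x}| .
\]
On $\Gamma$, Proposition \ref{pW} gives $|S-1|\le C|\kappa|^3e^{C|\kappa|}$. There we also have $|\kappa^2-\mu^2|\ge|\kappa|^2/C$ and $\Re(\kappa x)\ge|\kappa\rho|/C$. Using \eqref{atoms} for the atoms, we obtain
\begin{equation}\label{bounds}
\begin{gathered}
\int_\Gamma\|\xi_\kappa\|^2\,d|m|\le\frac{C\theta}{|\rho|},\qquad|m_0|\,\|\xi_\mu\|^2\le C\theta^2|e^{-2\mu\rho}|,\\
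|m_n|\,\|\xi_{\kappa_n}\|^2\le\frac C{|n|}\,|e^{-2\kappa_n\rho}|\quad(n\ne0).
\end{gathered}
\end{equation}
Hence $F=\int\xi_\kappa\xi_\kappa^T\,dm$ converges in trace norm, locally uniformly in \eqref{dom}. The operator $B_v$ in \eqref{inteq}, acting on $L^2(|m|)$, is a product of two Hilbert--Schmidt operators, and
\begin{equation}\label{Delta}
\det(1+B_v)=\det(1+M_vF)=\Delta_0+v\Delta_1 .
\end{equation}
The dependence on $v$ is affine because $v$ multiplies an operator of rank one. The determinant does not depend on the scaling factor $\theta$, so $\Delta_0$ and $\Delta_1$ are analytic in $(\mu,\rho)$.

\begin{proposition}\label{pexact}
There is a function $C(\mu)$, analytic for $|\mu|<\mu_0$ and with $C(0)=C_0$, such that in the domain \eqref{dom}
\begin{equation}\label{exact}
D(\mu,\rho)=C(\mu)\,e^{\rho b}\Big(\frac x\rho\Big)^a\mu^{-\nu-1/2}\Big(\Delta_0\,g_\mu(x)+\Delta_1\,g_\mu'(x)\Big).
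\end{equation}
\end{proposition}

\begin{proof}
First let $\mu>0$, let $\rho$ be real and large, and take $v=g_\mu'/g_\mu$. As $\rho\to\infty$ we have $v\to\mu$. So $B_v\to0$ in trace norm by \eqref{bounds}, and $1+B_v$ is invertible. The Riccati equation $v'=V+\mu^2-v^2$ and \eqref{B} give $\frac d{dx}B_v(z,\kappa)=-f_zf_\kappa$. By \eqref{inteq} and \eqref{ainf2},
\[
\frac d{dx}\ln\big(g_\mu\det(1+B_v)\big)=v-\int f_\kappa\,q(\kappa)\,dm=\alpha_\infty .
\]
Comparison with \eqref{dD} and \eqref{ainf} proves \eqref{exact} with some factor $C(\mu)$ independent of $\rho$.

To find this factor we use a special case of a theorem of Basor and Ehrhardt \cite[Theorem 1.1]{BE}. If $\nu>-1$ and $\varphi$ is an even Schwartz function, then the compression of $e^{\varphi(\sqrt L)}$ to $L^2(0,\rho)$ has determinant
\[
\exp\Big(\rho\,\hat\varphi(0)-\frac\nu2\varphi(0)+\frac I2+o(1)\Big),\qquad I=\int_0^\infty y\,\hat\varphi(y)^2dy,\qquad\rho\to\infty .
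\]
We take $\varphi$ as in \eqref{phihat}. Since $g_\mu(x)\sim e^{\mu x}$ and $\hat\varphi(0)=b+\mu$, we get
\[
C(\mu)=\Big(\frac{\mu^2}{1-e^{-\mu^2}}\Big)^{\nu/2}\exp\Big(\frac{I+\ln\mu}2-\mu\ell\Big).
\]
By the first expression in \eqref{phihat}, $I-\int_1^\infty e^{-2\mu y}\,dy/y$ is analytic for $|\mu|<\mu_0$. Hence so are $I+\ln\mu$ and $C(\mu)$. The second expression gives
\[
I=\frac1{2\pi}\sum_{n\ge1}\frac{s_n}n\,e^{-n\mu^2}=-\frac12\ln\big(1-e^{-\mu^2}\big)+\frac1{2\pi}\sum_{n\ge1}\frac{s_n-\pi}n\,e^{-n\mu^2}.
\]
As $s_n=\pi+O(n^{-1/2})$, it follows that $C(0)=C_0$. Analytic continuation, first in $\rho$ and then in $\mu$, completes the proof.
\end{proof}

\section{The oscillating part of the operator $F$}

As $\arg\rho\to-\pi/4$, the exponentials $e^{-2\kappa_n\rho}$ with $n<0$ cease to decay. In this section we construct a model for their contribution to $F$.

Since $|c|\le1$, we have
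\[
|K_{ln}|\le\frac1{4\pi(ln)^{1/4}(\sqrt l+\sqrt n)} .
\]
We apply Schur's test with the sequence $n^{-1/2}$, and use $\int_0^\infty s^{-3/4}(1+\sqrt s)^{-1}ds=2\pi$. This gives the first of the bounds
\begin{equation}\label{norms}
\big\|\,(|K_{ln}|)\,\big\|\le\frac12,\qquad\|u\|^2\le\frac{\zeta(3/2)}{2(2\pi)^{3/2}}<\frac1{12}.
\end{equation}
For $n\ge1$ let
\[
\kappa_n^0=e^{-i\pi/4}k_n,\qquad\xi_n^0=\big(-\kappa_n^0e^{-\kappa_n^0\eta s},\,0,\,1\big)\in\mathcal H,\qquad A_n=e^{i\pi/4}u_n^2\,\xi_n^0(\xi_n^0)^T .
\]
The vector $\xi_n^0$ has norm $O(k_n^{1/2})$, and its derivative in $k_n$ has norm $O(k_n^{-1/2})$. With Proposition \ref{pW}(3) this yields
\begin{equation}\label{An}
\|A_n\|_1\le C/n,\qquad\|A_{n+1}-A_n\|_1\le C/n^2 .
\end{equation}
Let $\Xi:\ell^2\to\mathcal H$ have the columns $u_n\xi_n^0$. Its Gram matrix has entries $O(|K_{ln}|+|u_lu_n|)$, so $\Xi$ is bounded by \eqref{norms}. Direct integration gives
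\[
e^{i\pi/4}\,\Xi^TM_v\Xi=K+e^{i\pi/4}v\,uu^T=:K_v .
\]

Call a diagonal matrix $Y$ \emph{admissible} if $\sum|Y_n|<\infty$ and $\|Y\|\le\frac43$. For such $Y$ put
\[
F_0[Y]=\sum_nY_nA_n=e^{i\pi/4}\,\Xi\, Y\Xi^T,\quad\Lambda[Y]=\tr\ln(1+KY),\quad\Theta[Y]=u^TY(1+KY)^{-1}u .
\]
If $|v|\le1$, then $\|K_vY\|\le\frac79$. The identities $(1+AB)^{-1}=1-A(1+BA)^{-1}B$ and $\det(1+AB)=\det(1+BA)$ therefore show that
\begin{equation}\label{model}
\big\|(1+M_vF_0[Y])^{-1}\big\|\le C,\qquad\det(1+M_vF_0[Y])=e^{\Lambda[Y]}\big(1+e^{i\pi/4}v\,\Theta[Y]\big).
\end{equation}
Take $v=0$ and differentiate the logarithm of the determinant along the segment between two admissible matrices. By \eqref{model}, this gives $|\Lambda[Y]-\Lambda[\tilde Y]|\le C\|F_0[Y]-F_0[\tilde Y]\|_1$. Summation by parts and \eqref{An} then lead to
\begin{equation}\label{lip}
\big|\Lambda[Y]-\Lambda[\tilde Y]\big|\le C\,\|Y-\tilde Y\|_*,\qquad\|Y\|_*=\sum_{n\ge1}\frac{|Y_1+\dots+Y_n|}{n^2}.
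\end{equation}

\begin{proposition}\label{plimit}
Let $R>0$, $|E|<1$ and $|\Im E|<1/(2R)$. The limit in \eqref{ThLa} exists, and $\Lambda_\nu$ and $\Theta_\nu$ are analytic in $E$. For $0<\varsigma\le1$, let $Y^\varsigma$ be given by \eqref{Y} with $R+i\varsigma$ in place of $R$. Then $Y^\varsigma$ is admissible, and
\[
\Lambda[Y^\varsigma]\to\Lambda_\nu(R,E),\qquad\Theta[Y^\varsigma]\to\Theta_\nu(R,E)\qquad\text{as }\varsigma\downarrow0 .
\]
\end{proposition}

\begin{proof}
Since $\Re\sqrt{2\pi n+E}\ge2$, we have $|Y_n^\varsigma|\le e^{1/4}<\frac43$ for $0\le\varsigma\le1$. For $\varsigma>0$ the entries are summable. With $R$ fixed,
\[
Y_n^\varsigma=e^{-i\pi\nu}e^{2i(R+i\varsigma)k_n}+O(n^{-1/2}).
\]
Comparing the sum with an integral, we find $Y_1^\varsigma+\dots+Y_n^\varsigma=O(\sqrt n)$, uniformly in $\varsigma\in[0,1]$ and in $E$. Hence $Y^{(N)}$ and $Y^\varsigma$ both converge to $Y$ in the norm $\|\cdot\|_*$, uniformly in $E$. The claims about $\Lambda$ follow from \eqref{lip}. Those about $\Theta$ follow from the Neumann series, because $Y^\varsigma\to Y$ strongly.
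\end{proof}

\section{Asymptotics of the determinant -- proof of Theorem \ref{t1}}

Take $\varepsilon<\min(\mu_0,\frac14)$, so that Proposition \ref{plimit} applies to $E=k^2$ for $k\in\Omega$. All functions in \eqref{main} are even and continuous in $k$. We may therefore assume that $\mu=e^{-i\pi/4}k$ is nonzero and that $\Re\mu\ge0$, which means $\Re k+\Im k\ge0$. In $\Omega$ this forces $\Im k\ge-1/R$.

Put $\rho=e^{-i\pi/4}(R+i\varsigma)$ with $0<\varsigma\le1$. Then $(\mu,\rho)$ lies in one of the domains \eqref{dom}, and $|e^{-2\mu\rho}|\le C$. The estimates below are uniform in $\varsigma$.

By \eqref{bounds}, the ray $\Gamma$ and the atom at $\mu$ contribute $O(\theta^2)$ to the trace norm of $F$. The atoms with $n>0$ contribute $O(e^{-R})$. The remaining atoms lie at the points
\[
\kappa=\kappa_{-n}=e^{-i\pi/4}\sqrt{2\pi n+k^2}=\kappa_n^0+O(\theta^2/k_n),\qquad n\ge1,
\]
where $\sigma_\kappa=-ie^{-i\pi\nu}$. For these, \eqref{atoms}, Proposition \ref{pW}(3) and \eqref{hasy} give
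\[
m_{-n}\,e^{-2\kappa x}=e^{i\pi/4}u_n^2\,Y_n^\varsigma\big(1+O(\theta^2/k_n)\big),\qquad\big\|e^{\kappa x}\xi_\kappa-\xi_n^0\big\|\le C\theta k_n^{-1/2}.
\]
Therefore $\|m_{-n}\xi_\kappa\xi_\kappa^T-Y_n^\varsigma A_n\|_1\le C\theta k_n^{-3}$. This is summable in $n$, so
\[
\big\|F-F_0[Y^\varsigma]\big\|_1\le C\theta .
\]
By the resolvent bound in \eqref{model},
\[
\det(1+M_vF)=\det\big(1+M_vF_0[Y^\varsigma]\big)\big(1+O(\theta)\big),\qquad|v|\le1 .
\]
Taking $v=0$ and $v=1$ in \eqref{Delta} and \eqref{model}, we get
\begin{equation}\label{D01}
\Delta_0=e^{\Lambda[Y^\varsigma]}\big(1+O(\theta)\big),\qquad\Delta_1=e^{\Lambda[Y^\varsigma]}\big(e^{i\pi/4}\Theta[Y^\varsigma]+O(\theta)\big).
\end{equation}

It remains to rewrite the Bessel function. Regard $\Phi$ as a function of its argument $R$, and let
\[
\tilde R=e^{i\pi/4}x=R+i\varsigma+e^{i\pi/4}\ell_0+O(\theta^2).
\]
Then $\partial_x=e^{i\pi/4}\partial_{\tilde R}$ and
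\[
\mu^{-\nu-1/2}g_\mu(x)=\sqrt{2\pi}\,e^{-i\pi(2\nu+1)/8}\,\Phi(\tilde R).
\]
We have $\Phi''=(V-k^2)\Phi$, and $V-k^2=O(\theta^2)$ between $R$ and $\tilde R$. Hence, up to errors $O(\theta^2(|\Phi|+|\Phi'|))$,
\[
\Phi(\tilde R)=\Phi+(\tilde R-R)\Phi',\qquad\Phi'(\tilde R)=\Phi' .
\]
Also $C(\mu)(x/\rho)^a=C_0(1+O(\theta))$. We substitute these facts and \eqref{D01} into \eqref{exact} and let $\varsigma\downarrow0$. By \eqref{DT} and Proposition \ref{plimit}, the result is \eqref{main}. \qed

\section{Asymptotics of the eigenvalues -- proof of Theorem \ref{t2}}

We first show that modes of small loss occur only near $\lambda=1$.

\begin{proposition}\label{paway}
For every $\epsilon>0$ there is $c_\epsilon>0$ such that, for $R\ge1$, each eigenvalue of $T_\nu$ with $|\lambda-1|\ge\epsilon$ satisfies $1-|\lambda|^2\ge c_\epsilon R^{-2}$.
\end{proposition}

\begin{proof}
Put $d^2=1-|\lambda|^2$. We may assume that $d$ is small in terms of $\epsilon$. Let $f\in L^2(0,R)$ be a normalized eigenfunction of the compression of $e^{-iL}$, and let $\phi$ be its Hankel transform. Then
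\[
\int_0^\infty\big|e^{-ip^2}-\lambda\big|^2|\phi(p)|^2dp=\big\|(e^{-iL}-\lambda)f\big\|^2=d^2 .
\]
In particular $d>0$. Let $p_0<p_1<\dots$ be the positive solutions of $e^{-ip^2}=\lambda/|\lambda|$, and put $I_n=\{p>0:|p^2-p_n^2|<8d\}$. Outside these intervals $|e^{-ip^2}-\lambda|\ge4d$, so the mass of $|\phi|^2$ there is at most $\frac1{16}$.

The intervals $I_n$ lie in $p\ge\sqrt\epsilon/2$ and have length at most $C_\epsilon d$. Their translates $I_n'=I_n+|I_n|$ are disjoint from each other and from all $I_l$. By the Cauchy--Schwarz inequality,
\[
\int_{I_n}|\phi|^2\le2\int_{I_n'}|\phi|^2+2|I_n|^2\int_{I_n\cup I_n'}|\phi'|^2 .
\]
Now $(\nu+\frac12)\phi/p-\phi'$ is the Hankel transform of order $\nu+1$ of $yf(y)$, so its norm is at most $R$. Summing over $n$ gives $\frac{15}{16}\le\frac18+C_\epsilon'd^2R^2$.
\end{proof}

A number $e^{-ik^2}$ is an eigenvalue of $T_\nu$ exactly when the determinant \eqref{main} vanishes. Let $d(k)$ be the distance from $kR$ to the set $\{\pm j_{\nu,n}\}$. The large argument asymptotics of $J_\nu$ and $J_\nu'$ give
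\[
\Big|\frac{\Phi'}\Phi\Big|=\frac1R\Big|\frac12+\frac{kR\,J_\nu'(kR)}{J_\nu(kR)}\Big|\le C\theta\Big(1+\frac1{d(k)}\Big).
\]
Fix $d_0\in(0,1)$ so that the discs of radius $d_0$ about the points $\pm j_{\nu,n}$ are disjoint. The function $\delta_\nu$ is bounded. After decreasing $\varepsilon$, for large $R$ the bracket in \eqref{main} therefore differs from $\Phi$ by at most $|\Phi|/2$ wherever $d(k)\ge d_0$. So there are no zeros in that part of $\Omega$.

Put $\varepsilon_1=\varepsilon/2$. By Rouch\'e's theorem, each disc $|kR-j_{\nu,n}|<d_0$ with $j_{\nu,n}\le\varepsilon_1R$ contains exactly one zero. The map $k\mapsto e^{-ik^2}$ is injective on the union of these discs, so the eigenvalues are simple and distinct.

At such a zero, \eqref{main} gives $\Phi/\Phi'=-\delta_\nu(R,k^2)+O(\theta)$. Write $j=j_{\nu,n}$. If $d_0$ is small, then $k\Phi/\Phi'=(kR-j)(1+O(kR-j))$ in the disc, uniformly in $n$. Hence $kR-j=O(k)$, and
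\[
k\big(R+\delta_\nu(R,k^2)+O(\theta)\big)=j .
\]
Here $\theta=O(n/R)$. Moreover $\partial_E\Theta_\nu=O(R)$ and $k^2-j^2/R^2=O(\theta^2/R)$, so we may replace $k^2$ by $j^2/R^2$ in $\delta_\nu$. This proves \eqref{eig}. For fixed $n$ we may in the same way replace $j^2/R^2$ by $0$. This gives \eqref{loss}, because the positive zeros of $J_{-1/2}$ and $J_{1/2}$ are the numbers $\pi n/2$ with $n$ odd and even, respectively.

Finally, let $\lambda$ be an eigenvalue with $|\lambda|\ge1-\varepsilon_2R^{-2}$. If $\varepsilon_2$ is small, Proposition \ref{paway} shows that $\lambda=e^{-ik^2}$ with $|k|\le\varepsilon/4$. Since $2\,|\Re k\,\Im k|=-\ln|\lambda|\le R^{-2}$, we have $k\in\Omega$. Thus $\lambda$ is one of the eigenvalues \eqref{eig}. \qed

\section{The return probability -- proof of Theorem \ref{t3}}

The next identity is due to St\'ephan \cite{St}. We derive it from the Hankel determinant studied in \cite{BB}. The use of the Laguerre basis goes back to Slavnov \cite{Sl}.

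\begin{proposition}\label{pA}
For $t>0$ we have $\mathcal A(t)=\det(1-T_0)$ with $\omega=t/2$.
\end{proposition}

\begin{proof}
The $j$th term of $H_\Delta$ annihilates configurations whose spins at $j$ and $j+1$ agree. A configuration reached from $\Psi$ by $n$ exchanges corresponds to a Young diagram with at most $n$ boxes. Its disagreeing pairs correspond to corners, so there are $O(\sqrt n)$ of them. Thus $\langle\Psi,H_\Delta^n\Psi\rangle$ is $O(C^n\sqrt{n!})$, and it is the same for all sufficiently long chains. Consequently $\langle\Psi,e^{\tau H_\Delta}\Psi\rangle$ is entire in $\tau$. Rotating every second spin by $\pi$ about the third axis sends $H_1$ to $-H_{-1}$, so $\mathcal A(t)=\langle\Psi,e^{itH_{-1}}\Psi\rangle$.

Let $H^{(j)}$ be the $j$th term of $H_{-1}$, and put $\epsilon=\tau/(2N)$. The matrix $1+\tau H^{(j)}/N$ carries the six-vertex weights $(1,\epsilon,1+\epsilon)$, which lie on the line $\Delta=-1$. Let $U_e$ and $U_o$ be the products of these matrices over even and odd $j$, and set
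\[
Z_N=\big\langle\Psi,\,U_e(U_oU_e)^{N-1}\Psi\big\rangle .
\]
The coefficient of $\tau^n$ in $Z_N$ involves only the terms with $|j|\le n$. By the Lie product formula it tends to $\langle\Psi,H_{-1}^n\Psi\rangle/n!$.

The spins are frozen outside the intersection of the forward and backward light cones of the central bond. That intersection is an $N\times N$ square with domain wall boundary conditions. For $\epsilon>0$, the Izergin--Korepin formula \cite{ICK}, in the form used in \cite[Section 1]{BB}, therefore gives
\[
Z_N=\frac{\epsilon^{N^2}}{\prod_{l=0}^{N-1}l!^2}\,\det\bigg(\int_{-\infty}^0y^{l+n}e^{\epsilon y}dy+\int_0^\infty y^{l+n}e^{-y}dy\bigg)_{l,n=0}^{N-1}.
\]
We replace the monomials by the Laguerre polynomials $\sqrt\epsilon\,L_l(-\epsilon y)$, which are orthonormal for the first integral. This yields
\[
Z_N=\det\bigg(\delta_{ln}+\epsilon\int_0^\infty L_l(-\epsilon y)L_n(-\epsilon y)\,e^{-y}dy\bigg)_{l,n=0}^{N-1},
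\]
an identity between polynomials in $\tau$.

If $l/N\to s$, then $L_l(-\epsilon y)\to I_0(\sqrt{2\tau sy})$. Moreover $|L_l(-\epsilon y)|\le I_0(\sqrt{2|\tau|y})$ for all $l<N$. We expand the determinant in principal minors and use Hadamard's inequality and Weber's integral. It follows that $Z_N$ converges, locally uniformly in $\tau\in\mathbb C$, to
\[
\det\Big(1+\frac\tau2\,e^{\tau(s+s')/2}I_0\big(\tau\sqrt{ss'}\big)\Big)_{L^2(0,1)} .
\]
This function therefore equals $\langle\Psi,e^{\tau H_{-1}}\Psi\rangle$. For $\tau=it$, the substitution $s=x^2$, $s'=y^2$ turns the kernel into $-T_0(x,y)$ with $\omega=t/2$.
\end{proof}

Now apply Theorem \ref{t1} with $\nu=0$, $k=0$ and $R=\sqrt{2t}$. Then $\Phi=\sqrt R$ and $\Phi'=\Phi/(2R)$, while $2\Re(\rho\,b(0))=-\zeta(3/2)\sqrt{t/\pi}$. Taking the squared modulus in \eqref{main} proves Theorem \ref{t3}. \qed

\section{The oscillating terms -- proof of Theorem \ref{t4}}

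In this section $E=0$, so that $Y_n=e^{-i\pi\nu}e^{2ik_nR}$. Put $\Sigma_n=Y_1+\dots+Y_n$.

\smallskip
(1) We expand $\Theta_\nu=\sum_{l\ge0}(-1)^lu^TY(KY)^lu$ into monomials in the $Y_n$. By \eqref{norms}, the moduli of the coefficients add up to at most $2\|u\|^2<\frac16$. All frequencies are positive, so the mean is zero. The smallest frequency is $2k_1$, and its coefficient $e^{-i\pi\nu}u_1^2$ is not zero. Hence the real and imaginary parts are nonconstant almost periodic functions, and they have no limit.

\smallskip
(2) We use van der Corput's estimate \cite[Theorems 5.9 and 5.13]{Ti}. If $q\ge2$, and a real function $f$ satisfies $|f^{(q)}|\asymp\gamma$ on an interval of length at most $P$, then over that interval
\[
\sum e^{if(l)}=O\Big(1+P\gamma^{1/(2^q-2)}+P^{1-2^{2-q}}\gamma^{-1/(2^q-2)}\Big).
\]
Fix $\epsilon>0$, and let $R\ge1$ and $n\ge R^\epsilon$. Discard the first $\sqrt n$ terms of $\Sigma_n$, and split the rest into blocks contained in intervals $(P,2P]$. On such a block, $f(l)=2R\sqrt{2\pi l}$ has $\gamma=RP^{1/2-q}$.

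Since $1\le R\le P^{2/\epsilon}$, there is an integer $q\in[2,2+2/\epsilon]$ with $P^{-3/2}\le\gamma\le P^{-1/2}$. As $2^{2-q}>\frac32(2^q-2)^{-1}$, the estimate saves a power of $P$. Therefore $|\Sigma_n|\le C_\epsilon n^{1-c_\epsilon}$ for $n\ge R^\epsilon$, with some $c_\epsilon>0$. For smaller $n$ we use $|\Sigma_n|\le n$. By \eqref{lip},
\[
|\Lambda_\nu(R)|\le C\|Y\|_*\le C\epsilon\ln R+C_\epsilon' ,
\]
where $C$ does not depend on $\epsilon$. This proves (2).

\smallskip
(3) For $X\ge1$,
\[
\frac1X\int_0^X|\Sigma_n|^2\,dR\le n+\sum_{l\ne l'\le n}\frac1{|k_l-k_{l'}|}\le Cn^{3/2}\ln(2n).
\]
We have $\|Y-Y^{(N)}\|_*=\sum_{n>N}n^{-2}|\Sigma_n-\Sigma_N|$. So \eqref{lip} and Minkowski's inequality give
\begin{equation}\label{B2}
\sup_{X\ge1}\bigg(\frac1X\int_0^X\big|\Lambda_\nu(R)-\Lambda[Y^{(N)}]\big|^2dR\bigg)^{1/2}\le CN^{-1/5}.
\end{equation}
Each $\Lambda[Y^{(N)}]$ is a uniformly convergent power series in $Y_1,\dots,Y_N$ without constant term. By the Kronecker--Weyl theorem it has a limiting distribution, which has compact support and mean zero. Together with \eqref{B2} this proves (3).

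\smallskip
(4) We follow Bohr's classical argument for Dirichlet series, in its form with Riesz products. Let $\mathcal M$ denote the mean value in $R$. For a finite set $\mathcal P$ of primes and $|z|\le1$, put
\[
\Pi_z(R)=\prod_{n\in\mathcal P}\Big(1+\Re\big(ze^{-2ik_nR}\big)\Big)\ge0,\qquad\chi(z)=\mathcal M\big[\Lambda_\nu\Pi_z\big].
\]
By \eqref{B2}, the mean exists and is the limit of the corresponding means for $\Lambda[Y^{(N)}]$.

The square roots of the squarefree integers are linearly independent over $\mathbb Q$. Hence $\mathcal M[\Pi_z]=1$. Up to the factor $2\sqrt{2\pi}$, every frequency of $\Lambda[Y^{(N)}]$ is a combination of these square roots with nonnegative integer coefficients. So the terms of $\Pi_z$ containing $\bar z$ contribute nothing to $\chi$. Also, for prime $n$ the frequency $2k_n$ arises only from the monomial $K_{nn}Y_n$. Thus $\chi$ is a polynomial in $z$ with
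\[
\chi(0)=0,\qquad\chi'(0)=\frac{e^{-i\pi\nu}}2\sum_{n\in\mathcal P}K_{nn},\qquad K_{nn}=\frac{1+O(n^{-1/2})}{8\pi n}.
\]

Suppose that, for one of the two signs, $\pm\Re\Lambda_\nu(R)\le A$ for all large $R$. Then $\pm\Re\chi\le A$ in the unit disc, and Carath\'eodory's inequality gives $|\chi'(0)|\le2A$ for every $\mathcal P$. This contradicts the divergence of the sum of the reciprocals of the primes. \qed

\end{document}
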